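\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Fvol}{Fvol}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\fpt}{fpt}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gr}{Gr}
\newcommand{\nvol}{\widehat{\vol}}
\newcommand{\eHK}{e_{\mathrm{HK}}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
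\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}

\begin{document}

\title{Convergence of $F$-Volume and Linear Bounds for $F$-Signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $F$-volumes of the prime characteristic reductions of a complex klt pair converge to its normalized volume $\widehat{\mathrm{vol}}$. We deduce that in dimension $d$ the $F$-signatures of the reductions lie asymptotically between $\widehat{\mathrm{vol}}/(d!\,d^{d-1})$ and $\widehat{\mathrm{vol}}/(d!\,2^{d-1})$. These results answer questions of Xu--Zhuang and Liu--Pande, and they determine the limit $F$-signature of every two-dimensional klt pair. We also compare $F$-pure and log canonical thresholds, uniformly over all ideals of a general reduction and with the optimal constant.
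\end{abstract}

\maketitle

\section{Introduction}

In this article a \emph{klt pair} $(R,\Delta)$ consists of the local ring $(R,\fm)$ of a normal complex variety of dimension $d\geq 2$ at a closed point and an effective $\QQ$-divisor $\Delta$ such that $K_R+\Delta$ is $\QQ$-Cartier and $(\Spec(R),\Delta)$ is Kawamata log terminal. We write $(R_\mu,\Delta_\mu)$ for its reductions to prime characteristic, taken over algebraically closed fields. Limits in $\mu$ are taken as the reduction becomes general; see Section~\ref{subsec: models}. For a pair defined over $\ZZ$, they are limits as $p\to\infty$.

\subsection{$F$-volume and normalized volume}

The normalized volume of a klt pair was introduced by Li \cite{Li18}. By a theorem of Liu \cite{Liu18}, it can be written as
\[
\nvol(R,\Delta)=\inf_{\fa}\ \lct(\fa)^d\,e(\fa),
\]
where $\fa$ runs over the $\fm$-primary ideals and $e(\fa)$ is the Hilbert--Samuel multiplicity. Replacing the log canonical threshold by the $F$-pure threshold gives Liu's \emph{$F$-volume} of a strongly $F$-regular pair \cite{LLX20,LiuPande}:
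\[
\Fvol(R_\mu,\Delta_\mu)=\inf_{\fa}\ \fpt(\fa)^d\,e(\fa).
\]

For a fixed ideal in characteristic $0$, the $F$-pure thresholds of its reductions converge to its log canonical threshold. This does not control the $F$-volume, since the ideals approaching the infimum may change with $\mu$ and have unbounded colength. Whether the $F$-volumes converge to the normalized volume is asked in \cite[Section~6]{LLX20} and is Problem~46 in the list of Xu and Zhuang \cite{XZ26}. We show that they do.

\begin{maintheorem}\label{main: F-volume}
For every klt pair $(R,\Delta)$,
\[
\lim_{\mu}\Fvol(R_\mu,\Delta_\mu)=\nvol(R,\Delta).
\]
\end{maintheorem}

\subsection{Limit of $F$-signature}

Following \cite{TY26}, set $s(R)=\liminf_\mu s(R_\mu)$. Carvajal-Rojas, Schwede, and Tucker asked whether $s(R)>0$ when $R$ is of klt type \cite[Question~5.9]{CRST18}. After partial results in \cite{TY26,LiuPande}, this was proved by Luo and Polstra \cite{LuoPolstra} and by Ajit and Apsley \cite{AjitApsley}. Their lower bounds depend on a Jacobian element attached to a Noether normalization. When $R$ is standard graded of embedding dimension $d+c$, Luo and Polstra also obtain
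\[
s(R)\geq C(d,c)\,\nvol(R,\Delta)^d
\]
in \cite[Main Theorem~3]{LuoPolstra}. Liu and Pande asked for a bound that is linear in the volume, with a constant depending only on $d$ \cite[Question~7.2]{LiuPande}. They obtained comparisons between the two invariants for certain threefold singularities. Our second result gives such a bound for all klt pairs.

\begin{maintheorem}\label{main: F-signature}
For every klt pair $(R,\Delta)$ of dimension $d$,
\[
\frac{\nvol(R,\Delta)}{d!\,d^{\,d-1}}\ \leq\ \liminf_\mu s(R_\mu,\Delta_\mu)\ \leq\ \limsup_\mu s(R_\mu,\Delta_\mu)\ \leq\ \frac{\nvol(R,\Delta)}{d!\,2^{\,d-1}}.
\]
In particular, $s(R)\geq \nvol(R,\Delta)/(d!\,d^{\,d-1})$. If $d=2$, then $\lim_\mu s(R_\mu,\Delta_\mu)$ exists and equals $\frac14\nvol(R,\Delta)$.
\end{maintheorem}

Thus the bound of Luo and Polstra holds with no grading and no dependence on the embedding dimension, and the exponent $d$ drops to $1$. The upper bound shows that this exponent is optimal. The formula in dimension two was proved for binomial curves in the plane, and predicted for homogeneous ones, in \cite[Section~7]{BCPT26}.

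\begin{remark}
The upper bound is the easy half of Main Theorem~\ref{main: F-signature}. It is attained in every dimension by the hypersurface $x_0^d+\cdots+x_d^d=0$, by the computation in \cite{CSTZ}. For $d\geq 3$ we do not prove that the limit exists, and we do not expect our lower constant to be optimal. The natural candidate is $d^{-d}$, the value at a smooth point; compare \cite{MPST19} and Remark~\ref{rem: sharp constant}.
\end{remark}

\subsection{Thresholds and $\alpha_F$-invariants}

Let $W$ be a globally $F$-regular $\QQ$-Fano variety with $rK_W$ Cartier. Its $\alpha_F$-invariant, introduced by Pande \cite{Pande23}, is $r\cdot\inf\fpt(g)\deg(g)$, where $g$ runs over the nonzero homogeneous elements of positive degree in the section ring of $-rK_W$. The constants in the next theorem are both optimal.

\begin{maintheorem}\label{main: thresholds}
\leavevmode
\begin{enumerate}
\item Let $(R,\Delta)$ be a klt pair of dimension $d$ and let $\varepsilon>0$. For general $\mu$, every nonzero proper ideal $\fa\subseteq R_\mu$ satisfies
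\[
\frac{\lct(\fa)}{d+\varepsilon}\leq \fpt(\fa)\leq \lct(\fa).
\]
\item If $W$ is a K-semistable complex $\QQ$-Fano variety of dimension $n\geq1$, then
\[
\liminf_\mu\alpha_F(W_\mu)\geq \frac{1}{n+1}.
\]
\end{enumerate}
\end{maintheorem}

Part (2) is the Frobenius analogue of the bound of Fujita and Odaka for Tian's $\alpha$-invariant \cite{FO18}.

\subsection{Methods and Relation to Earlier Work}

We show that the $F$-volume is computed, up to an error independent of the characteristic, by ideals containing a fixed power of the maximal ideal. The starting point is the Taylor map with cleared denominators of \cite[Lemma~3.1]{LuoPolstra} and \cite[Section~2]{AjitApsley}. Those articles use that its coefficients preserve the splitting ideals. We evaluate the Taylor map at constants, which produces a unipotent group of automorphisms, and then take two further steps.
\begin{itemize}
\item By the Borel fixed point theorem, any $\fm$-primary ideal degenerates to an invariant ideal with the same colength and no larger $F$-pure threshold.
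\item An invariant ideal is a Frobenius power up to a controlled error. Its Frobenius root has bounded colength, so it can be compared with an ideal in characteristic $0$.
\end{itemize}

The first step is a substitute, on a singular variety, for the degeneration to monomial ideals used in regular rings by de Fernex, Ein, and Musta\c{t}\u{a} \cite{dFEM04} and by Takagi and Watanabe \cite{TW04}. Approximating a volume by ideals of bounded colength, together with a Lech-type inequality and a Hilbert scheme, is the strategy of Blum and Liu \cite{BL21} in characteristic $0$.

That $F$-signature and $F$-volume agree up to dimensional constants is known \cite{LLX20,LiuPande}. Main Theorem~\ref{main: F-volume} therefore already answers the question of Liu and Pande, and Section~\ref{sec: F-signature} obtains the constants stated above. The upper bound there is a local form of a duality argument of Pande \cite{Pande23}, and we claim no novelty for it; see also \cite[Proposition~7.1]{LiuPande}.

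\section{Preliminaries}

\subsection{Multiplicities, Valuations, and Normalized Volume}\label{subsec: multiplicities}

Let $(R,\fm)$ be the local ring at a closed point of a normal variety of dimension $d\geq2$ over an algebraically closed field. We write $\ell$ for length and $e(R)=e(\fm)$. If $\fa$ is $\fm$-primary and $0\neq g\in\fm$, then $e(\fa;R/gR)$ denotes the multiplicity of $\fa$ on the $(d-1)$-dimensional ring $R/gR$. When $g\in\fa$ we have $\fa^{n-1}\subseteq(\fa^n:g)$ for all $n$, and hence
\begin{equation}\label{eq: multiplicity mod element}
e(\fa)\leq e(\fa;R/gR).
\end{equation}

For a divisorial valuation $v$ centered at $\fm$ and a real number $t$, let $\fa_t(v)=\{g\in R\mid v(g)\geq t\}$ and $\vol(v)=\lim_{t\to\infty}d!\,\ell(R/\fa_t(v))/t^d$. Suppose $v$ is the only Rees valuation of an $\fm$-primary ideal $\fa$. Then $\overline{\fa^n}=\fa_{nv(\fa)}(v)$. Together with the degree formula of Rees \cite{Rees61}, this gives
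\begin{equation}\label{eq: Rees}
e(\fa)=v(\fa)^d\vol(v)\qquad\text{and}\qquad e(\fa;R/gR)=e(\fa)\,\frac{v(g)}{v(\fa)}\quad\text{for }0\neq g\in\fm.
\end{equation}

Given $\Delta$ with $K_R+\Delta$ $\QQ$-Cartier, let $A(v)$ denote the log discrepancy of $v$. In every characteristic we set $\lct(\fa)=\inf A(v)/v(\fa)$, the infimum running over divisorial valuations with a center on $\Spec(R)$.

Now let $(R,\Delta)$ be a klt pair. A \emph{Koll\'ar component} is a prime divisor $E$ on a normal projective birational model $Y\to\Spec(R)$ with the following properties: $E$ is the preimage of the closed point, the morphism is an isomorphism away from $E$, the divisor $-E$ is $\QQ$-Cartier and relatively ample, and $(Y,E+\Delta_Y)$ is plt. Here $\Delta_Y$ is the strict transform of $\Delta$. By \cite[Theorem~27]{Liu18} and \cite[Theorem~1.3]{LX20}, see also \cite{LLX20},
\begin{equation}\label{eq: volume}
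\nvol(R,\Delta)=\inf_\fa\ \lct(\fa)^de(\fa)=\inf_E\ A(\ord_E)^d\vol(\ord_E),
\end{equation}
where $E$ runs over the Koll\'ar components. This number is positive \cite{Li18}.

Let $v=\ord_E$ for a Koll\'ar component $E$, and let $\fa=\fa_m(v)$ with $m$ sufficiently divisible. Then $\fa\mathcal O_Y=\mathcal O_Y(-mE)$, so $v$ is the only Rees valuation of $\fa$. Since $(Y,E+\Delta_Y)$ is log canonical, $\lct(\fa)=A(v)/m$.

\subsection{$F$-singularities}

An \emph{$F$-regular pair} will mean a strongly $F$-regular pair $(R,\Delta)$ such that:
\begin{itemize}
\item $R$ is as in Section~\ref{subsec: multiplicities}, over an algebraically closed field $k$ of characteristic $p>0$;
\item for some $r$ prime to $p$, the divisor $r\Delta$ is integral and $r(K_R+\Delta)$ is Cartier.
\end{itemize}
We only consider powers $q=p^e$ and $q'=p^{e'}$ with $e,e'\geq1$ that are congruent to $1$ modulo $r$. The $F^e_*R$-module $\Hom_R(F^e_*R((q-1)\Delta),R)$ then has a single generator $\Phi_e$, which we regard as a map $F^e_*R\to R$. Moreover, $\Phi_e\circ F^e_*\Phi_{e'}$ is a generator at level $e+e'$; see \cite{Schwede09}. The $e$th splitting ideal is
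\[
I_e=\{g\in R\mid \Phi_e(F^e_*(gR))\subseteq\fm\}.
\]
It satisfies $\fm^{[q]}\subseteq I_e\subseteq\fm$ and $I_e^{[q']}\subseteq I_{e+e'}$, and its formation commutes with completion.

For a nonzero proper ideal $\fa$, let $\nu_e(\fa)=\max\{n\mid \fa^n\not\subseteq I_e\}$. The $F$-signature \cite{BST12} and the $F$-pure threshold \cite{TW04} are the limits
\[
s(R,\Delta)=\lim_{e\to\infty}\frac{\ell(R/I_e)}{q^d}\leq s(R)\qquad\text{and}\qquad \fpt(\fa)=\lim_{e\to\infty}\frac{\nu_e(\fa)}{q}>0.
\]

\begin{lemma}\label{lem: basic facts}
Let $(R,\Delta)$ be an $F$-regular pair.
\begin{enumerate}
\item The function $\fpt$ preserves inclusions and depends only on the integral closure. Moreover, $\fpt(\fa^n)=\fpt(\fa)/n$, $\fpt(\fa^{[q]})=\fpt(\fa)/q$, and $\fpt(\fa+\fb)\leq\fpt(\fa)+\fpt(\fb)$.
\item $\fpt(\fm)\leq d$ and $\fpt(I_e)\leq d/q$.
\item If $g\notin I_e$, then $v(g)\leq (q-1)A(v)$ for every divisorial valuation $v$. In particular, $\fpt(\fa)\leq\lct(\fa)$.
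\item Let $0\neq f\in\fm$, and let $t\geq0$ be such that $(q-1)t\in\ZZ$. Then the $e$th splitting ideal of $(R,\Delta+t\Div(f))$ is $(I_e:f^{(q-1)t})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the definition of $\nu_e$.

For (2), let $\fc$ be a reduction of $I_e$ generated by $d$ elements. Then $\fc^{dq'}\subseteq\fc^{[q']}\subseteq I_{e+e'}$ for all $q'$, so $\fpt(\fc)\leq d/q$. The argument for $\fm$ is the same.

For (3), the pair $(R,\Delta+\frac1{q-1}\Div(g))$ is sharply $F$-pure, so it is log canonical by \cite[Theorem~3.3]{HW02}.

For (4), the generator for the new pair is $\Phi_e(F^e_*(f^{(q-1)t}\cdot-))$.
\end{proof}

We also use the standard inequalities for the Hilbert--Kunz multiplicity of an $\fm$-primary ideal \cite{Huneke13}:
\begin{equation}\label{eq: HK}
\frac{e(\fa)}{d!}\leq \eHK(\fa)\leq \ell(R/\fa)\,\eHK(\fm)\leq \ell(R/\fa)\,e(R).
\end{equation}

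\subsection{Models and Reduction to Prime Characteristic}\label{subsec: models}

Let $(R,\Delta)$ be a klt pair and write $R=S_\fm$ with $S$ a normal domain of finite type over $\CC$. A \emph{model} consists of a finitely generated subring $B\subseteq\CC$, a flat $B$-algebra $S_B\subseteq S$ of finite type with $S_B\otimes_B\CC=S$, and spreadings $\fm_B$ and $\Delta_B$ of $\fm$ and $\Delta$, where $S_B/\fm_B=B$. A \emph{reduction} is a ring homomorphism $\mu:B\to\Fpbar$ for some prime $p$. We let $R_\mu$ be the localization of $S_B\otimes_B\Fpbar$ at the image $\fm_\mu$ of $\fm_B$.

A statement holds for \emph{general} $\mu$ if there is $0\neq b\in B$ such that it holds whenever $\mu(b)\neq0$. For a real valued function $\phi$ of $\mu$, we let $\liminf_\mu\phi$ be the supremum of those $t$ with $\phi(\mu)\geq t$ for general $\mu$. We define $\limsup_\mu$ and $\lim_\mu$ similarly.

Suppose $B\subseteq B'\subseteq\CC$ with $B'$ finitely generated, and let $0\neq b'\in B'$. Then a general $\mu$ extends to a reduction of $B'$ that does not kill $b'$ \cite[Proposition~5.23]{AM69}. We may therefore enlarge $B$ freely. The $F$-signature is unchanged when a finite ground field is replaced by its algebraic closure \cite[Theorem~5.6]{Yao06}, so $\liminf_\mu s(R_\mu)$ is the invariant $s(R)$ of \cite{TY26,LuoPolstra}.

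By \cite[Corollary~3.4]{Takagi04}, the general reduction of a klt pair is an $F$-regular pair. We record the usual consequence for a single ideal.

\begin{lemma}\label{lem: one ideal}
Let $(R,\Delta)$ be a klt pair, $\fa$ a nonzero proper ideal, and $0<\varepsilon<1$. For general $\mu$,
\[
(1-\varepsilon)\lct(\fa)\leq\fpt(\fa_\mu)\leq\lct(\fa_\mu)\leq\lct(\fa).
\]
If $\fa$ is $\fm$-primary, then also $e(\fa_\mu)=e(\fa)$ and $\ell(R_\mu/\fa_\mu)=\ell(R/\fa)$ for general $\mu$.
\end{lemma}

\begin{proof}
Choose a rational $t$ with $(1-\varepsilon)\lct(\fa)\leq t<\lct(\fa)$, an integer $m>t$, and a product $f$ of $m$ general elements of $\fa$. The pair $(R,\Delta+\frac tm\Div(f))$ is klt, so its general reduction is strongly $F$-regular. Hence $\fpt(\fa_\mu^m)\geq\fpt(f_\mu)\geq t/m$. The second inequality is Lemma~\ref{lem: basic facts}(3). For the third, spread out a divisor computing $\lct(\fa)$. The last assertion follows from generic freeness of the associated graded ring of $\fa_B$.
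\end{proof}

\section{Stable Ideals and Frobenius Roots}\label{sec: stable ideals}

\begin{definition}
A \emph{Taylor datum} for a pair $(R,\Delta)$ over a field $k$ consists of elements $x_1,\ldots,x_d\in R$, a nonzero element $c\in\fm$, an element $h\in\fm^2$ vanishing on the support of $\Delta$, and a $k$-algebra homomorphism
\[
T:R\to R[[y_1,\ldots,y_d]],\qquad T(f)=\sum_{\beta\in\NN^d}D_\beta(f)\,y^\beta,
\]
such that $D_0$ is the identity, $D_\beta(R)\subseteq h^{|\beta|}R$ for all $\beta$, and $T(x_i)=x_i+cy_i$ for all $i$. An ideal $J$ is \emph{stable} if $D_\beta(J)\subseteq J$ for all $\beta$.
\end{definition}

The following construction is that of \cite[Lemma~3.1]{LuoPolstra} and \cite[Section~2]{AjitApsley}. We follow the latter, working over the base of a model.

\begin{lemma}\label{lem: Taylor exists}
A klt pair has a Taylor datum that is defined over a model and induces a Taylor datum on the general reduction.
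\end{lemma}

\begin{proof}
Let $K$ be the fraction field of $S_B$. Choose a transcendence basis $x_1,\ldots,x_d\in S_B$ of $K$ over $B$, and generators $z_1,\ldots,z_m$ of the $B$-algebra $S_B$. Choose $P_j\in B[x][Z]$ with $P_j(x,z_j)=0$ and $\delta_j:=\frac{\partial P_j}{\partial Z}(x,z_j)\neq0$, and put $\delta=\prod_j\delta_j$. By separability, the rule $x_i\mapsto x_i+\delta^2y_i$ extends to a $B$-algebra homomorphism $T_0:K\to K[[y]]$ that is the identity modulo $(y)$.

Since $\delta_j$ divides $\delta$, Taylor expansion gives
\[
P_j(x+\delta^2y,\,z_j+\delta Z)=\delta\delta_j\,(Z+G_j)\qquad\text{with } G_j\in(y,Z^2)S_B[y,Z].
\]
By Hensel's lemma, $Z+G_j$ has a root $w_j\in(y)S_B[[y]]$. By the uniqueness in Hensel's lemma over $K[[y]]$, we have $T_0(z_j)=z_j+\delta w_j$. Thus $T_0(S_B)\subseteq S_B[[y]]$.

Choose $0\neq h\in\fm_B^2$ vanishing on the support of $\Delta_B$. Let $T$ be $T_0$ followed by the substitution $y\mapsto hy$, and let $c=\delta^2h$. The map $T$ is $B$-linear, so it survives base change and localization. Finally, $c_\mu\neq0$ for general $\mu$.
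\end{proof}

For the rest of this section, $(R,\Delta)$ is an $F$-regular pair over $k$ with a fixed Taylor datum.

\begin{lemma}\label{lem: automorphisms}
For each $a\in k^d$, the series $\sigma_a=\sum_\beta a^\beta D_\beta$ defines a $k$-algebra automorphism of $\widehat R$. It acts trivially on $\Gr_\fm(R)$ and preserves $I_e\widehat R$ for every $e$. An $\fm$-primary ideal $J$ is stable if and only if $J\widehat R$ is preserved by every $\sigma_a$.

In particular, the ideals $I_e^n$ and $(\fm^n)^{[q]}$ are stable for all $n\geq1$.
\end{lemma}

\begin{proof}
The series converges because $D_\beta(R)\subseteq\fm^{2|\beta|}$. It defines a local homomorphism $R\to\widehat R$, and hence an endomorphism of $\widehat R$, which is the identity modulo $h$. As $h\in\fm^2$, this endomorphism acts trivially on $\Gr_\fm(R)$, so it is an automorphism. It maps each prime containing $h$ into itself, and therefore onto itself. Hence it preserves the pullback of $\Delta$ to $\widehat R$, and with it the splitting ideals of the completed pair.

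Let $J$ be $\fm$-primary and $f\in J$. The class of $\sigma_a(f)$ in $R/J$ is a polynomial in $a$ whose coefficients are the classes of the $D_\beta(f)$. Since $k$ is infinite, it vanishes for all $a$ if and only if every $D_\beta(f)$ lies in $J$.
\end{proof}

\begin{proposition}[Degeneration Lemma]\label{prop: degeneration}
Let $J_0\subseteq J$ be $\fm$-primary ideals with $J_0$ stable. There is a stable ideal $J'\supseteq J_0$ such that
\[
\ell(R/J')=\ell(R/J)\qquad\text{and}\qquad\fpt(J')\leq\fpt(J).
\]
\end{proposition}

\begin{proof}
Let $G\subseteq\mathrm{GL}(R/J_0)$ be the subgroup generated by the $\sigma_a$. The map $a\mapsto\sigma_a$ is a morphism from $\mathbb A^d$ that sends $0$ to the identity. Therefore $G$ is closed and connected \cite[Proposition~2.2]{Borel91}. It acts trivially on the graded pieces of the $\fm$-adic filtration, so it is unipotent.

Consider the Grassmannian of subspaces of $R/J_0$ of codimension $\ell(R/J)$. Let $Z$ be the subset consisting of the $J'/J_0$ such that $J'$ is an ideal and
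\[
(J')^{\nu_e(J)+1}\subseteq I_e\qquad\text{for all }e.
\]
Being an ideal is a closed condition. So is $(J')^n\subseteq I_e$. Indeed, the spaces $J'/(J_0\cap I_e)$ form a vector bundle on the Grassmannian, and the condition says that the multiplication map from its $n$th tensor power to $R/I_e$ vanishes. Thus $Z$ is a projective variety, and it contains $J/J_0$.

Every element of $G$ is induced by an automorphism of $\widehat R$ that preserves all the $I_e\widehat R$. Hence $G$ acts on $Z$. By the Borel fixed point theorem \cite[Theorem~10.4]{Borel91}, it has a fixed point $J'/J_0$. The ideal $J'$ is stable by Lemma~\ref{lem: automorphisms}, and $\nu_e(J')\leq\nu_e(J)$ for all $e$.
\end{proof}

For $N\geq1$, put
\begin{equation}\label{eq: theta}
\theta(N)=d!\,(1+e(R))\,\ell\big(R/(\fm^N+c^dR)\big).
\end{equation}
Since $c\neq0$, we have $\theta(N)=O(N^{d-1})$.

\begin{proposition}[Root Lemma]\label{prop: root}
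Let $J$ be a stable $\fm$-primary ideal containing $(\fm^N)^{[q]}$, and let $\fb=\{g\in R\mid g^q\in J\}$. Then $\fm^N\subseteq\fb\subseteq\fm$, and
\begin{enumerate}
\item $c^{dq}J\subseteq\fb^{[q]}\subseteq J$;
\item $\fpt(\fb)\leq q\fpt(J)$;
\item $e(\fb)\leq d!\,\ell(R/J)/q^d+\theta(N)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The containments $\fm^N\subseteq\fb\subseteq\fm$ and $\fb^{[q]}\subseteq J$ are clear, and the last one gives (2).

Let $K$ be the fraction field of $R$, extend $T$ to a homomorphism $K\to K[[y]]$, and let $\Lambda=\{0,\ldots,q-1\}^d$. Suppose $f=\sum_{\alpha\in\Lambda}g_\alpha^qx^\alpha$ with $g_\alpha\in K$. Modulo $(y_1^q,\ldots,y_d^q)$ we have $T(g_\alpha^q)\equiv g_\alpha^q$, and so $T(f)\equiv\sum_\alpha g_\alpha^q(x+cy)^\alpha$. Rescaling $y$ gives the identity
\[
\sum_{\beta\in\Lambda}c^{-|\beta|}D_\beta(f)\,y^\beta=\sum_{\alpha\in\Lambda}g_\alpha^q\,(x+y)^\alpha
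\]
in $K[y]$. Substitute $y-x$ for $y$ and compare the coefficients of $y^\alpha$:
\begin{equation}\label{eq: inversion}
(c^dg_\alpha)^q=\sum_{\beta\in\Lambda,\ \beta\geq\alpha}\binom{\beta}{\alpha}(-x)^{\beta-\alpha}\,c^{\,dq-|\beta|}\,D_\beta(f).
\end{equation}
All the exponents $dq-|\beta|$ are positive.

Taking $f=0$ shows that the $x^\alpha$ with $\alpha\in\Lambda$ are linearly independent over $K^q$. They form a basis, since $[K:K^q]=q^d$. If $f\in R$, then the right side of \eqref{eq: inversion} lies in $R$, so $c^dg_\alpha\in R$ by normality. If $f\in J$, then it lies in $J$, so $c^dg_\alpha\in\fb$. As $c^{dq}f=\sum_\alpha(c^dg_\alpha)^qx^\alpha$, this proves (1). It also proves that
\begin{equation}\label{eq: conductor}
c^{dq}R\subseteq\sum_{\alpha\in\Lambda}R^qx^\alpha,
\end{equation}
where $R^q$ is the subring of $q$th powers.

For (3), put $L=\ell(R/(\fb+c^dR))$, and let $g_1,\ldots,g_n\in R$ lift a $k$-basis of $R/(\fb:c^d)$. We claim that the $nq^d$ elements $g_i^qx^\alpha$ are linearly independent modulo $J$. Since $k$ is perfect, a linear combination of them has the form $\sum_\alpha(\sum_ia_{i\alpha}g_i)^qx^\alpha$ with $a_{i\alpha}\in k$. If it lies in $J$, then $c^d\sum_ia_{i\alpha}g_i\in\fb$ for each $\alpha$, so all $a_{i\alpha}$ vanish. This proves the claim, and therefore
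\begin{equation}\label{eq: colength}
\ell(R/\fb)=n+L\leq\frac{\ell(R/J)}{q^d}+L.
\end{equation}

The containment \eqref{eq: conductor} holds with any $q'$ in place of $q$. It shows that the image of $c^{dq'}R$ in $R/\fb^{[q']}$ has dimension at most $(q')^d\ell(R/\fb)$. Hence
\[
\ell\big(R/\fb^{[q']}\big)\leq (q')^d\,\ell(R/\fb)+\ell\big(R/(\fb+c^dR)^{[q']}\big).
\]
Divide by $(q')^d$, let $q'\to\infty$, and apply \eqref{eq: HK} to obtain
\[
\frac{e(\fb)}{d!}\leq\eHK(\fb)\leq\ell(R/\fb)+e(R)L.
\]
Now (3) follows from \eqref{eq: colength} and the inequality $L\leq\ell(R/(\fm^N+c^dR))$.
\end{proof}

The error terms in the next theorem involve neither $p$ nor the ideal $\fa$.

\begin{theorem}\label{thm: approximation}
Let $n,N\geq1$ be integers. For every $\fm$-primary ideal $\fa$ there is an ideal $\fb$ with $\fm^N\subseteq\fb\subseteq\fm$ and
\[
\fpt(\fb)^de(\fb)\leq\left(1+\frac{dn}{N}\right)^d\left(\fpt(\fa)^de(\fa)+\frac{\theta(N)+1}{n^d}\right).
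\]
\end{theorem}

\begin{proof}
Let $t=\fpt(\fa)$ and $j=\lceil ntq\rceil$. Take $q$ so large that
\[
d!\,\ell(R/\fa^j)/q^d\leq n^dt^de(\fa)+1.
\]
Put $J_0=(\fm^N)^{[q]}$ and $J=\fa^j+J_0$. By Lemma~\ref{lem: basic facts},
\[
\fpt(J)\leq\frac tj+\frac{d}{Nq}\leq\frac1q\left(\frac1n+\frac dN\right).
\]
Let $J'$ be the stable ideal given by Proposition~\ref{prop: degeneration}, and let $\fb=\{g\mid g^q\in J'\}$. Since $\ell(R/J')=\ell(R/J)\leq\ell(R/\fa^j)$, Proposition~\ref{prop: root} yields
\[
\fpt(\fb)\leq\frac1n\left(1+\frac{dn}N\right)\qquad\text{and}\qquad e(\fb)\leq n^dt^de(\fa)+1+\theta(N).\qedhere
\]
\end{proof}

\section{Limits of $F$-Volumes and Uniform Comparison of Thresholds}

In this section $(R,\Delta)$ is a klt pair with a Taylor datum as in Lemma~\ref{lem: Taylor exists}. We first extend Lemma~\ref{lem: one ideal} from a single ideal to all ideals of bounded colength.

\begin{proposition}\label{prop: bounded ideals}
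Fix $N\geq1$ and $0<\varepsilon<1$. For general $\mu$ and every ideal $\fb$ with $\fm_\mu^N\subseteq\fb\subseteq\fm_\mu$, there is an $\fm$-primary ideal $\fb_0\subseteq R$ such that $e(\fb_0)=e(\fb)$ and
\[
(1-\varepsilon)\lct(\fb_0)\leq\fpt(\fb)\leq\lct(\fb)\leq\lct(\fb_0).
\]
\end{proposition}

\begin{proof}
Let $H$ be the Hilbert scheme of nonempty closed subschemes of the finite $B$-scheme $\Spec(S_B/\fm_B^N)$. It is of finite type over $B$, and the ideals $\fb$ in the statement are its $\Fpbar$-points over $\mu$. By noetherian induction it suffices to prove the following. Every integral closed subscheme $Z\subseteq H$ has a dense open subset whose points over general $\mu$ satisfy the conclusion.

If $Z$ does not dominate $\Spec(B)$, then it has no points over a general $\mu$. Otherwise, choose a dense affine open $\Spec(B')\subseteq Z$. Then $B'$ is a finitely generated domain containing $B$, so the inclusion $B\subseteq\CC$ extends to an embedding $B'\subseteq\CC$. The universal ideal in $S_B\otimes_BB'$ generates an $\fm$-primary ideal $\fb_0\subseteq R$.

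Now $S_B\otimes_BB'$ is a model of $R$. The $\Fpbar$-points of $\Spec(B')$ are the reductions of this model, and the ideals they parametrize are the reductions of $\fb_0$. By Lemma~\ref{lem: one ideal}, applied to $\fb_0$ and this model, the conclusion holds on a dense open subset of $\Spec(B')$.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main: F-volume}]
Let $\fa\subseteq R$ be $\fm$-primary. By Lemma~\ref{lem: one ideal}, $\Fvol(R_\mu,\Delta_\mu)\leq\lct(\fa)^de(\fa)$ for general $\mu$. Taking the infimum over $\fa$ gives
\[
\limsup_\mu\Fvol(R_\mu,\Delta_\mu)\leq\nvol(R,\Delta).
\]

For the other direction, define $\theta(N)$ by \eqref{eq: theta} for the complex ring $R$. Fix $0<\varepsilon<1$ and an integer $m\geq1$, and set $n=m^d$ and $N=m^{d+1}$. For general $\mu$, the number $\theta(N)$ is the same for $R_\mu$ as for $R$, by Lemma~\ref{lem: one ideal}. By Proposition~\ref{prop: bounded ideals} and \eqref{eq: volume}, for general $\mu$ every $\fb$ with $\fm_\mu^N\subseteq\fb\subseteq\fm_\mu$ satisfies
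\[
\fpt(\fb)^de(\fb)\geq(1-\varepsilon)^d\,\nvol(R,\Delta).
\]
Apply Theorem~\ref{thm: approximation} to all $\fm_\mu$-primary ideals of $R_\mu$. For general $\mu$ we obtain
\[
(1-\varepsilon)^d\,\nvol(R,\Delta)\leq\left(1+\frac dm\right)^d\left(\Fvol(R_\mu,\Delta_\mu)+\frac{\theta(m^{d+1})+1}{m^{d^2}}\right).
\]
The last fraction does not depend on $\mu$. It is $O(1/m)$, because $\theta(m^{d+1})=O(m^{d^2-1})$. Take $\liminf_\mu$, and then let $m\to\infty$ and $\varepsilon\to0$.
\end{proof}

The powers of a splitting ideal are already stable. Applying the Root Lemma to them shows that a splitting ideal lies deep inside a single valuation ideal.

\begin{theorem}\label{thm: splitting ideal valuation}
Let $\varepsilon>0$. For general $\mu$ and every $e$, there is a divisorial valuation $v$ centered at $\fm_\mu$ such that the splitting ideal $I_e$ of $(R_\mu,\Delta_\mu)$ satisfies
\[
v(I_e)\geq\frac{q\,A(v)}{d+\varepsilon}.
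\]
\end{theorem}

\begin{proof}
Let $t_0=\frac12\lct(c)$. Choose $\eta>0$ and $N\geq1$ with
\[
\frac{1-2\eta}{d}-\frac{d}{Nt_0}\geq\frac1{d+\varepsilon}.
\]
Take $\mu$ so general that $\lct(c_\mu)\geq t_0$ and Proposition~\ref{prop: bounded ideals} holds for $N$ and $\eta$.

The ideal $J=I_e^N$ is stable and contains $(\fm_\mu^N)^{[q]}$. Let $\fb=\{g\mid g^q\in J\}$. Proposition~\ref{prop: root}(2) and Lemma~\ref{lem: basic facts}(2) give $\fpt(\fb)\leq d/N$. Hence $\lct(\fb)\leq d/((1-\eta)N)$ by Proposition~\ref{prop: bounded ideals}. So there is a divisorial valuation $v$, necessarily centered at $\fm_\mu$, with $v(\fb)\geq(1-2\eta)NA(v)/d$.

By Proposition~\ref{prop: root}(1), $c_\mu^{dq}I_e^N\subseteq\fb^{[q]}$. Since $v(c_\mu)\leq A(v)/t_0$,
\[
v(I_e)\geq\frac qN\big(v(\fb)-d\,v(c_\mu)\big)\geq qA(v)\left(\frac{1-2\eta}d-\frac d{Nt_0}\right).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main: thresholds}(1)]
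The upper bound is Lemma~\ref{lem: basic facts}(3). Let $v$ be as in Theorem~\ref{thm: splitting ideal valuation}. Since $\fa^{\nu_e(\fa)+1}\subseteq I_e$,
\[
\lct(\fa)\leq\frac{A(v)}{v(\fa)}\leq(d+\varepsilon)\,\frac{\nu_e(\fa)+1}{q}.
\]
Now let $e\to\infty$.
\end{proof}

\begin{remark}
The constant $d$ cannot be lowered, even at a smooth point with $\Delta=0$. For $p\geq d$, the polynomial $g=x_1^{p+1}+\cdots+x_d^{p+1}$ defines the cone over a smooth hypersurface, so $\lct(g)=d/(p+1)$. On the other hand $g\in\fm^{[p]}$, so $\fpt(g)\leq1/p$.
\end{remark}

\section{Linear Bounds for the $F$-Signature}\label{sec: F-signature}

We begin with two lemmas in a fixed characteristic. The first gives the upper bound.

\begin{lemma}\label{lem: upper bound}
If $(R,\Delta)$ is an $F$-regular pair, then $s(R,\Delta)\leq\Fvol(R,\Delta)/(d!\,2^{d-1})$.
\end{lemma}

\begin{proof}
Send $(g,g')$ to the $q$th power of the class of $\Phi_e(F^e_*(gg'))$ in $k$. This defines a nondegenerate $k$-bilinear form on $R/I_e$. Let $\fa$ be $\fm$-primary and $j=\lceil(\nu_e(\fa)+1)/2\rceil$. Then $\fa^{2j}\subseteq I_e$, so the image of $\fa^j$ in $R/I_e$ is isotropic. It therefore has dimension at most $\frac12\ell(R/I_e)$, which gives $\ell(R/I_e)\leq2\ell(R/\fa^j)$. Dividing by $q^d$ and letting $e\to\infty$,
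\[
s(R,\Delta)\leq\frac2{d!}\left(\frac{\fpt(\fa)}2\right)^de(\fa).\qedhere
\]
\end{proof}

The second lemma says that a valuation which nearly computes the $F$-volume is large on the splitting ideals. It is a Frobenius counterpart of the bounds for $\alpha$-invariants in \cite{FO18} and \cite[Lemma~3.4]{Zhuang24}. Let
\[
\rho(u)=\frac{d^d}{(d-1)^{d-1}}\,u(1-u)^{d-1}.
\]
On $[0,1/d]$ this function increases strictly from $0$ to $1$.

\begin{lemma}\label{lem: near minimizer}
Let $(R,\Delta)$ be an $F$-regular pair, and let $v$ be the only Rees valuation of an $\fm$-primary ideal $\fa$. Suppose $0<\kappa<1/d$ and
\[
\Fvol(R,\Delta)>\rho(\kappa)\,A(v)^d\vol(v).
\]
Then $v(I_e)\geq\kappa qA(v)$ for every $e$.
\end{lemma}

\begin{proof}
Write $A=A(v)$. Suppose that $0\neq g\in I_e$ has $u:=v(g)/(qA)<\kappa$. The number $w=(d-1)u/(1-u)$ is rational, and $0<w<1$. After replacing $\fa$ by a power, we can find $j\geq1$ with $v(g^j)=wm$, where $m=v(\fa)$. Let $\fc=\fa+g^jR$. By \eqref{eq: multiplicity mod element} and \eqref{eq: Rees},
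\[
e(\fc)\leq e(\fa;R/g^jR)=w\,m^d\vol(v).
\]

Suppose $\fc^n\not\subseteq I_{e+e'}$. Then $g^{ij}f\notin I_{e+e'}$ for some $0\leq i\leq n$ and some $f\in\fa^{n-i}$. Since $g^{q'}\in I_{e+e'}$, we have $ij<q'$, and therefore $iwm<uqq'A$. By Lemma~\ref{lem: basic facts}(3), we also have $iwm+(n-i)m\leq qq'A$. Combining the two inequalities,
\[
nm\leq qq'A+(1-w)\,im\leq qq'A\left(1-u+\frac uw\right)=qq'A\,\frac{d(1-u)}{d-1}.
\]
Hence $\fpt(\fc)\leq\frac Am\cdot\frac{d(1-u)}{d-1}$, and
\[
\Fvol(R,\Delta)\leq\fpt(\fc)^de(\fc)\leq\rho(u)A^d\vol(v).
\]
This contradicts the hypothesis, because $\rho(u)<\rho(\kappa)$.
\end{proof}

We will apply Lemma~\ref{lem: near minimizer} to reductions of a Koll\'ar component $E\subseteq Y$. Let $v=\ord_E$ and $\fa=\fa_m(v)$ be as in Section~\ref{subsec: multiplicities}. For general $\mu$, the scheme $Y_\mu$ is normal, $E_\mu$ is a prime divisor, and $\fa_\mu\mathcal O_{Y_\mu}=\mathcal O_{Y_\mu}(-mE_\mu)$. Thus $v_\mu=\ord_{E_\mu}$ is the only Rees valuation of $\fa_\mu$, and $A(v_\mu)=A(v)$. By \eqref{eq: Rees} and Lemma~\ref{lem: one ideal}, we also have $\vol(v_\mu)=\vol(v)$.

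\begin{proof}[Proof of Main Theorem~\ref{main: thresholds}(2)]
Let $R$ be the local ring at the vertex of the cone over $W$ with respect to $-rK_W$, so that $d=n+1$. The degree valuation $v$ comes from a Koll\'ar component, and $A(v)=1/r$. Since $W$ is K-semistable, $\nvol(R,0)=A(v)^d\vol(v)$ by \cite[Theorem~1.2]{LX20}; see also \cite{Li17}.

Let $0<\kappa<1/d$. By Main Theorem~\ref{main: F-volume}, Lemma~\ref{lem: near minimizer} applies to $v_\mu$ for general $\mu$. For a nonzero homogeneous $g\in\fm_\mu$ we have $g^{\nu_e(g)+1}\in I_e$, so $(\nu_e(g)+1)\deg(g)\geq\kappa q/r$. Letting $e\to\infty$ gives $\alpha_F(W_\mu)\geq\kappa$.
\end{proof}

Equality holds for $W=\mathbb P^n$, as one sees by taking $g$ to be a power of a linear form.

To prove the lower bound in Main Theorem~\ref{main: F-signature}, we filter $R_\mu/I_e$ by the powers of one element and apply Lemma~\ref{lem: near minimizer} at each step.

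\begin{proof}[Proof of Main Theorem~\ref{main: F-signature}]
The upper bound follows from Lemma~\ref{lem: upper bound} and Main Theorem~\ref{main: F-volume}.

Fix $0<\kappa<1/d$ and an integer $M\geq1$. By \eqref{eq: volume} there is a Koll\'ar component whose valuation $v$, with $A=A(v)$ and $V=\vol(v)$, satisfies
\[
\rho(\kappa)A^dV<\nvol(R,\Delta)\leq A^dV.
\]
Let $m>A$ be sufficiently divisible, and let $f$ be a general element of $\fa_m(v)$. Then $v(f)=m$. Since $\lct(\fa_m(v))=A/m<1$, we also have $\lct(f)=A/m$.

For $0\leq i<M$, put
\[
u_i=\frac iM\qquad\text{and}\qquad\Delta_i=\Delta+u_i\,\frac Am\Div(f).
\]
For every divisorial valuation $v'$ we have $\frac Am v'(f)\leq A(v')$. So the log discrepancy of $v'$ with respect to $\Delta_i$ is at least $(1-u_i)A(v')$, with equality for $v'=v$. Therefore $(R,\Delta_i)$ is a klt pair, and
\[
\nvol(R,\Delta_i)\geq(1-u_i)^d\,\nvol(R,\Delta)>\rho(\kappa)\big((1-u_i)A\big)^dV.
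\]
Apply Main Theorem~\ref{main: F-volume} to these finitely many pairs. For general $\mu$, the valuation $v_\mu$ then satisfies the hypothesis of Lemma~\ref{lem: near minimizer} for each pair $(R_\mu,\Delta_{i,\mu})$. We may also assume that $v_\mu(f_\mu)=m$ and that $p$ does not divide the denominator of $A/(mM)$.

Fix such a $\mu$ and drop it from the notation. Let $I_e$ be the splitting ideal of $(R,\Delta)$, where $e$ is so divisible that $j=(q-1)A/(mM)$ is an integer. By Lemma~\ref{lem: basic facts}(4), the splitting ideal of $(R,\Delta_i)$ is $(I_e:f^{ij})$. Lemma~\ref{lem: near minimizer} therefore gives
\[
(I_e:f^{ij})\subseteq\fa_{t_i}(v),\qquad\text{where }t_i=\kappa(1-u_i)qA.
\]
Multiplication by $f^{ij}$ induces an isomorphism
\[
\frac{R}{(I_e:f^{ij})+f^jR}\ \cong\ \frac{I_e+f^{ij}R}{I_e+f^{(i+1)j}R}.
\]
Moreover, $(\fa_t(v):f^j)=\fa_{t-jm}(v)$ for every $t$. Consequently,
\[
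\ell(R/I_e)\geq\sum_{i=0}^{M-1}\ell\left(\frac R{\fa_{t_i}(v)+f^jR}\right)=\sum_{i=0}^{M-1}\Big(\ell\big(R/\fa_{t_i}(v)\big)-\ell\big(R/\fa_{t_i-jm}(v)\big)\Big).
\]
Here $jm=(q-1)A/M$. Divide by $q^d$ and let $e\to\infty$. Writing $z_+=\max\{z,0\}$ and restoring $\mu$, we find that for general $\mu$
\[
s(R_\mu,\Delta_\mu)\geq\frac{A^dV}{d!}\sum_{i=0}^{M-1}\left(\big(\kappa(1-u_i)\big)^d-\Big(\kappa(1-u_i)-\frac1M\Big)_+^d\right).
\]
The $i$th summand equals $\frac dM(\kappa(1-u_i))^{d-1}+O(M^{-2})$. So as $M\to\infty$ the sum tends to
\[
\int_0^1d\,\big(\kappa(1-u)\big)^{d-1}\,du=\kappa^{d-1}.
\]
Hence $\liminf_\mu s(R_\mu,\Delta_\mu)\geq\kappa^{d-1}\,\nvol(R,\Delta)/d!$. Letting $\kappa\to1/d$ proves the lower bound.

The remaining assertions follow, because $s(R_\mu)\geq s(R_\mu,\Delta_\mu)$ and the two bounds coincide when $d=2$.
\end{proof}

\begin{remark}\label{rem: sharp constant}
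We have not been able to decide whether $\liminf_\mu s(R_\mu,\Delta_\mu)\geq\nvol(R,\Delta)/d^d$ for $d\geq3$. The toric case indicates one difficulty. Let $Q\subseteq\mathbb R^n$, with $n=d-1$, be a sufficiently small rational polytope with barycenter $0$. For the toric pair attached to the cone over $Q$, the usual toric formulas read
\[
\nvol=n!\,|Q|\qquad\text{and}\qquad s=\int_0^1\big|tQ\cap(t-1)Q\big|\,dt\leq2^{-n}\,|Q\cap-Q|.
\]
The constant $d^{-d}$ would thus imply $|Q\cap-Q|\geq(2/e)^{n+o(n)}|Q|$ for all centered convex bodies, which is the rate attained by the simplex. The classical bound is $2^{-n}|Q|$ \cite{MP00}, and as far as we know the simplex rate is an open problem.
\end{remark}

\end{document}
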